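# Online Metric Matching Is $O(\log n\log\log n)$-Competitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm for online metric matching with adversarial requests that is $O(\log n\log\log n)$-competitive on every metric space, where $n$ is the number of server locations. The best previous bound was $O(\log^2 n)$, proved by Bansal, Buchbinder, Gupta and Naor in 2007. The new bound is within a factor $O(\log\log n)$ of the $\Omega(\log n)$ lower bound.

## 1. Introduction

In online metric matching, a finite set $S$ of servers in a metric space is known in advance. Requests arrive one at a time. Each must be matched immediately and irrevocably to an unused server, at a cost equal to their distance. We write $\mathrm{OPT}$ for the minimum total cost in hindsight.

**Previous results.** With $n$ servers, the optimal deterministic competitive ratio is $2n-1$ [KP93, KMV94]. For randomized algorithms against an oblivious adversary, Meyerson, Nanavati and Poplawski [MNP06] gave an $O(\log^3 n)$ upper bound and an $\Omega(\log n)$ lower bound. Bansal, Buchbinder, Gupta and Naor [BBGN14] improved the upper bound to $O(\log^2 n)$. Gupta and Lewi [GL12] obtained $O(\log n)$ for doubling metrics.

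Much later work, including that of Yang and Yu [YY24], obtains better guarantees from stochastic assumptions or predictions. For i.i.d. requests with as many requests as servers, constant ratios are now known on all metrics [B+26, FK26, FMV26]. In the adversarial model, the gap between $\log n$ and $\log^2 n$ has remained open; see [GRV26, B+26] for its status in late 2026. We close it up to a factor $O(\log\log n)$.

**Theorem 1.** *Let the servers $S$ occupy $n\ge3$ distinct locations in an arbitrary metric space. There is a randomized online algorithm such that, for every fixed sequence of at most $|S|$ requests,*
$$\mathbb E[\mathrm{cost}]\le O(\log n\log\log n)\cdot\mathrm{OPT}.$$

All implied constants are absolute. The number of requests need not be known, and a location may hold any number of servers. As usual in competitive analysis, running time is not restricted. Through the black-box transformation of [YY24], the theorem also replaces $\log^2 n$ by $\log n\log\log n$ in their guarantee for general metrics with predictions.

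**Outline.** The algorithm of [BBGN14] loses one logarithm by embedding into a tree and another by solving the problem on the tree. We arrange for these losses to add rather than multiply.

1. We maintain optimal partial matchings in which a request may be left unmatched at penalty $2^j$. These divide the requests into levels. The requests that reach level $j$ can each afford a budget $\rho_j\approx2^j\log n$ (Section 3).
2. We cover the servers that these matchings use at level $j$ by regions. In each region, a surviving server can be tracked at total cost $O(\rho_j)$. If many regions are needed, then the offline optimum has substantial length in places of fast volume growth. Volume growth telescopes over scales, so the regions are affordable (Section 4).
3. The regions overlap and compete for servers. We resolve all conflicts, within and across levels, at a constant-factor loss (Section 5).

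Several ingredients have known origins. Nested offline matchings appear in [KP93, KMV94], and simulating reassignments appears in [BBGN14]. Telescoping volume ratios are used in [FRT04]. Lemma 6 combines follow-the-perturbed-leader [KV05] with a chaining construction in the style of majorizing measures [Tal14]. Lemma 7 is a form of Shapley's substitutes property [Sha62]. The only external result we use without proof is the embedding theorem of [FRT04].

## 2. Preliminaries

Let $X$ be the set of $n$ server locations, called *sites*, with metric $d$. Moving every request to its nearest site costs at most $\mathrm{OPT}$ and at most doubles the optimum. So we assume that the requests $r_1,\dots,r_T$ lie in $X$. Write $R_t=\{r_1,\dots,r_t\}$. Scale $d$ so that distinct sites are at distance more than $1$.

Servers and requests are labelled objects. We identify them with their sites when measuring distances or testing membership in a set of sites.

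For multisets $P,P'$ of sites of equal size, let $\|P-P'\|$ be the minimum cost of a perfect matching between them. This is the transportation norm. It depends only on the signed measure $P-P'$ and is subadditive.

**Lemma 2.** *Suppose we maintain online sets $O(t)\subseteq S$ with $|O(t)|=t$. Then we can match the requests online at cost at most $\sum_t\|O(t)-O(t-1)-r_t\|$.*

*Proof.* Let $P(t)$ be the set of servers actually used by time $t$. Take an optimal matching between $(P(t-1)\setminus O(t))+r_t$ and $O(t)\setminus P(t-1)$. Serve $r_t$ by its partner $s$, which is unused. Then
$$\begin{aligned}d(r_t,s)+\|P(t)-O(t)\|&\le\|P(t-1)+r_t-O(t)\|\\&\le\|P(t-1)-O(t-1)\|+\|O(t)-O(t-1)-r_t\|.\end{aligned}$$
Sum over $t$. ∎

We use the theorem of Fakcharoenphol, Rao and Talwar [FRT04] in the following form. There is a random sequence $(\mathcal P_i)_{i\in\mathbb Z}$ of partitions of $X$, trivial for large $i$, in which each part of $\mathcal P_i$ has diameter at most $2^i$, and for all $x,y\in X$,
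$$\mathbb E\sum_i2^i\,\mathbf 1[\mathcal P_i\text{ separates }x,y]\le O(\log n)\,d(x,y).$$

Let $L=2^k$ be the least power of two with $L\ge\max\{2^7,\ln n\}$. Put
$$\lambda_j=2^j,\qquad\rho_j=L\lambda_j.$$
The *$j$-clusters* are the parts of $\mathcal P_{j+k}$. They have diameter at most $\rho_j$. Define a second metric
$$c(x,y)=d(x,y)+\sum_{j\ge1}11\lambda_j\,\mathbf 1[x,y\text{ lie in different }j\text{-clusters}].$$
Distances refer to $d$ unless $c$ is named.

Let $M^*$ be a fixed optimal offline matching for $d$, and let $W=c(M^*)$. Since $\lambda_j=2^{j+k}/L$,
$$\mathbb E\,W=O(\mathrm{OPT}).\tag{1}$$
From now on, fix the partitions and the request sequence. We will achieve expected cost $O(kLW)$.

For the analysis, let $\mu$ be the measure on $X$ in which every edge $e\in M^*$ puts mass $c(e)$ on each of its endpoints. Thus $\mu(X)=2W$.

## 3. Reference matchings

Choose $J\ge1$ with $\lambda_J>\max c$. For $0\le j\le J$, let $M_j(t)$ minimize
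$$c(M)+\lambda_j(t-|M|)$$
over all partial matchings $M$ between $R_t$ and $S$. To break ties, number all pairs (request index, server) in advance, and add $\varepsilon2^{-\nu}$ to the cost of pair number $\nu$, with $\varepsilon$ infinitesimal. The minimizer is then unique.

Let $U_j(t)\subseteq R_t$ and $F_j(t)\subseteq S$ be the requests and servers left unmatched by $M_j(t)$. Note that $U_J(t)=\emptyset$. For each *level* $1\le j\le J$, put
$$A_j(t)=U_{j-1}(t)\setminus U_j(t),\qquad B_j(t)=F_{j-1}(t)\setminus F_j(t).$$

**Lemma 3.**

1. *Every edge of $M_j(t)$ has $c$-length at most $\lambda_j$.*
2. *As $t$ increases, $U_j(t)$ grows and $F_j(t)$ shrinks.*
3. *We have $U_j(t)\subseteq U_{j-1}(t)$ and $F_j(t)\subseteq F_{j-1}(t)$. The symmetric difference of $M_{j-1}(t)$ and $M_j(t)$ consists of disjoint paths that pair $A_j(t)$ with $B_j(t)$. Each path lies in one $j$-cluster.*
4. *$\sum_{j=0}^J\lambda_j|U_j(T)|\le2W$.*

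*Proof.* (1) A longer edge could be dropped.

(2) Suppose a component of the symmetric difference of $M_j(t-1)$ and $M_j(t)$ avoids $r_t$. It can be switched in either matching, with opposite effects on the objective. This contradicts unique optimality. So the difference is empty or is one path starting at $r_t$. Its other end is either a newly matched server or a newly unmatched request.

(3) Consider a component with $x\in\{-1,0,1\}$ more edges from $M_j(t)$ than from $M_{j-1}(t)$. Let $\delta$ be the corresponding difference of perturbed costs. Unique optimality of the two matchings gives $x\lambda_{j-1}<\delta<x\lambda_j$, so $x=1$. Thus every component augments $M_{j-1}(t)$. By part 1 and the definition of $c$, none of its edges joins different $j$-clusters.

(4) Let $f(\lambda)\in[0,W]$ be the optimal objective at time $T$ with penalty $\lambda$. Evaluating $M_j(T)$ at penalty $\lambda_j/2$ gives $f(\lambda_j)-f(\lambda_j/2)\ge\lambda_j|U_j(T)|/2$. Sum over $j$. ∎

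The reference matchings may change drastically over time. The next lemma shows that their length is always locally dominated by the fixed measure $\mu$.

**Lemma 4 (locality).** *Let $Y\subseteq X$, and let $Y^+$ be the set of sites within $c$-distance $10\lambda_j$ of $Y$. The edges of $M_j(t)$ whose request lies in $Y$ have total $c$-length at most $2\mu(Y^+)$.*

*Proof.* Write $M=M_j(t)$ and $\lambda=\lambda_j$. Among the requests matched by $M$, say that $r'$ *follows* $r$ if $M^*(r')=M(r)$. This splits these requests into directed paths and cycles, possibly of one element.

For a run of consecutive requests, let $a$ be the total $c$-length of their $M$-edges, and $b$ that of their $M^*$-edges. Optimality of $M$ gives two inequalities.

- Always $a\le b+\lambda$. Indeed, we can drop the first request of the run and give the others their $M^*$-partners.
- If the run is a whole path or cycle, then $a\le b$. Here every request can take its $M^*$-partner, because the $M^*$-partner of the first request of a path is unmatched in $M$.

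Cut each path or cycle into runs. Close a run as soon as $a\ge2\lambda$, and merge any remainder into the preceding run if there is one. Every resulting run has $a\le5\lambda$. It either has $a\ge2\lambda$ or is a whole component. In both cases $b\ge a/2$.

Take a run containing a request $r$ located in $Y$. Its $M$-edges and $M^*$-edges form a walk. If the walk stays within $c$-distance $10\lambda$ of $r$, its $M^*$-edges contribute at least $b\ge a/2$ to $\mu(Y^+)$.

Otherwise, follow the walk from $r$, in a suitable direction, until it first leaves this ball. The part traversed has length more than $10\lambda$, of which at most $5\lambda$ is on $M$-edges. Each traversed $M^*$-edge has an endpoint in the ball. So these edges contribute at least $5\lambda\ge a$ to $\mu(Y^+)$.

Different runs use different $M^*$-edges. Summing over the runs that meet $Y$ proves the lemma. ∎

## 4. Regions

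Fix a level $j$, and write $\lambda=\lambda_j$, $\rho=\rho_j$ and $\Lambda=\{j+7,\dots,j+k\}$. Let $\operatorname{vol}(y,r)$ be the number of sites within distance $r$ of $y$. Define
$$h_i(y)=\ln\frac{\operatorname{vol}(y,2^{i+4})}{\operatorname{vol}(y,2^{i-1})},\qquad w_i(y)=\sqrt{2^ih_i(y)/\rho}.$$

The *reach* $D(y)$ is $2^m$, where $m$ is the least element of $\Lambda$ with
$$\sum_{i\in\Lambda,\ i\le m}w_i(y)>2.$$
If there is no such $m$, put $D(y)=\rho$. The *region* centered at $x\in X$ is
$$Z(x)=\{y\text{ in the }j\text{-cluster of }x:\ d(x,y)\le D(y)\}.$$
Note that the bound on the distance depends on $y$, not on $x$.

A level-$j$ *slot* $a$ is a labelled copy of a region, denoted $Z_a$. It will hold at most one server at a time.

### 4.1 Few slots suffice

**Lemma 5.** *There is a deterministic online rule for opening slots with the following properties.*

1. *At every time $t$, the servers of $B_j(t)$ can be assigned to distinct level-$j$ slots opened so far, each to a slot whose region contains it.*
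2. *The total numbers $N_j$ of level-$j$ slots satisfy $N_j\ge|U_{j-1}(T)|$ and $\sum_j\rho_jN_j=O(kLW)$.*

*Proof.* **The rule.** When a request enters $U_{j-1}$, open a *home slot* centered at that request. Lemma 3(3) pairs each $y\in B_j(t)$ with a request $u\in A_j(t)$. If $d(u,y)\le D(y)$, assign $y$ to the home slot of $u$. Otherwise call $y$ *far* at time $t$.

Far servers use *extra slots*. If they cannot all be assigned to distinct extra slots, Hall's theorem gives a set $Y$ of far servers that meets the regions of fewer than $|Y|$ extra slots. Open a pair of extra slots centered at each $y\in Y$, and repeat until an assignment exists. The bound below shows that this terminates.

**A measure to charge.** Define
$$\hat h_i(p)=\ln\frac{\operatorname{vol}(p,2^{i+5})}{\operatorname{vol}(p,2^{i-2})},\qquad\hat w_i(p)=\sqrt{2^i\hat h_i(p)/\rho}.$$
By telescoping, $\sum_{i\in\mathbb Z}\hat h_i(p)\le7\ln n$. By inclusion of balls,
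$$d(p,y)\le2^{i-2}\quad\Longrightarrow\quad\hat w_i(p)\ge w_i(y).\tag{2}$$

Let $\phi(z)=z\,\mathbf 1[z\ge1/k]$. Define a measure on $X\times\Lambda$ by
$$\sigma_j(p,i)=2^{5-i}\,\phi(\hat w_i(p))\,\mu(p).$$
Let $K_i(y)$ be the set of sites in the $j$-cluster of $y$ within distance $2^{i-2}$ of $y$. Put
$$K(y)=\{(p,i):\ i\in\Lambda,\ 2^i\le D(y),\ p\in K_i(y)\}.$$
For a set $Y$, define $K_i(Y)$ and $K(Y)$ by taking unions. We claim that every set $Y$ of servers that are far at the same time satisfies
$$\sigma_j(K(Y))\ge|Y|.\tag{3}$$

Fix $i\in\Lambda$, let $Y_i=\{y\in Y:D(y)\ge2^i\}$, and take any $Y'\subseteq Y_i$. The path of each $y\in Y'$ from Lemma 3(3) has length more than $2^i$. Starting at $y$, take a segment of this path with $c$-length between $2^{i-3}$ and $2^{i-3}+\lambda$. These segments are disjoint.

Every site within $c$-distance $10\lambda$ of the segment of $y$ lies in $K_i(y)$. This holds because $2^{i-3}+11\lambda\le2^{i-2}$, and because different $j$-clusters are at $c$-distance at least $11\lambda$. Applying Lemma 4 to both $M_j(t)$ and $M_{j-1}(t)$ gives
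$$2^{i-3}|Y'|\le4\mu(K_i(Y')).$$
Use this with $Y'=\{y\in Y_i:\phi(w_i(y))>\theta\}$, apply (2), and integrate over $\theta>0$:
$$\sum_{y\in Y_i}\phi(w_i(y))\le\sum_{p\in K_i(Y_i)}\sigma_j(p,i).\tag{4}$$

A far server $y$ has $D(y)<\rho$, since it lies in the same cluster as its paired request. So the terms $w_i(y)$ with $i\in\Lambda$ and $2^i\le D(y)$ sum to more than $2$. There are at most $k$ of them, so applying $\phi$ lowers their sum by at most $1$. Summing (4) over $i$ now proves (3).

**Counting extra slots.** We let each pair of extra slots, centered at $x$, *own* a measure of mass at most $1$ supported on $K(x)$. We maintain that the owned measures sum to at most $\sigma_j$.

Suppose pairs are opened for a set $Y$. If $(p,i)\in K(x)\cap K(y)$, then $x$ and $y$ share a cluster and $d(x,y)\le2^{i-1}\le D(y)$. Hence $y\in Z(x)$. By the choice of $Y$, fewer than $|Y|/2$ old pairs own anything in $K(Y)$. They own mass less than $|Y|/2$ there.

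Inequality (3) holds for all subsets of $Y$. By max-flow min-cut, there are measures of mass $1$ on the sets $K(y)$, $y\in Y$, whose sum is at most $\sigma_j$. Reduce them, by total mass at most $|Y|/2$, to make room for the old measures. Give the reduced measures to the new pairs.

Thus opening $|Y|$ pairs increases the owned mass by at least $|Y|/2$. Writing $|\sigma_j|$ for total mass, we obtain
$$N_j\le|U_{j-1}(T)|+4|\sigma_j|.$$

**Summing over levels.** Lemma 3(4) gives $\sum_j\rho_j|U_{j-1}(T)|\le4LW$. Next fix $(p,i)$. The quantity $\rho_j\sigma_j(p,i)$ is zero unless $\hat w_i(p)\ge1/k$, and in that case
$$\rho_j\sigma_j(p,i)=32\,\mu(p)\,\hat h_i(p)/\hat w_i(p).$$
The factor $1/\hat w_i(p)$ is multiplied by $\sqrt2$ when $j$ increases by one, and it is at most $k$ in every nonzero term. These factors therefore sum to at most $4k$. Hence
$$\sum_j\rho_j|\sigma_j|\le128k\sum_p\mu(p)\sum_i\hat h_i(p)=O(kLW).\tag{5}$$
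This proves the lemma. ∎

### 4.2 Each region is cheap to track

**Lemma 6.** *For every level-$j$ region $Z=Z(x)$ there is a random function $v:Z\to[0,\infty)$, with $\mathbb E\max v=O(1)$, that has the following property. Let $q_0\le q_1\le\dots\le q_b$ be fixed functions $Z\to\mathbb R\cup\{\infty\}$, with $q_b$ not identically $\infty$. Put $u_t=\max_y(v(y)-q_t(y))$. The maximizers $y_t$ are almost surely unique, and*
$$\mathbb E\sum_{t=1}^bd(y_{t-1},y_t)\le O(\rho)\bigl(1+\mathbb E[u_0-u_b]\bigr).$$

*Proof.* **Nets.** For each $i\in\Lambda$, scan the sites in nonincreasing order of $\operatorname{vol}(\cdot,2^{i-1})$. If $y$ is within distance $2^i$ of an earlier net point, let $\pi_i(y)$ be such a point. Otherwise make $y$ a net point and put $\pi_i(y)=y$. The balls of radius $2^{i-1}$ around net points are disjoint, and
$$\operatorname{vol}(\pi_i(y),2^{i-1})\ge\operatorname{vol}(y,2^{i-1}).$$

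**Features.** For $y\in Z$, let $m=m(y)$ be the least element of $\Lambda$ with $d(x,y)\le2^m$. Then $2^m\le D(y)$, so
$$\sum_{i\in\Lambda,\ i<m}w_i(y)\le2.\tag{6}$$
Give $y$ the following set $\mathcal F(y)$ of *features*. Each feature $f$ has a length $\ell_f$ and an entropy $H_f$.

- For each $i\in\Lambda$ with $i\le m$, the feature $f=(m,i,\pi_i(y))$, with
$$\ell_f=2^i,\qquad H_f=\ln\frac{\operatorname{vol}(x,2^{m+2})}{\operatorname{vol}(\pi_i(y),2^{i-1})}+(j+k-i+1).$$
- One feature belonging to $y$ alone, with $\ell_f=2^{j+6}$ and $H_f=1+\ln n$.

For fixed $(m,i)$, the balls in the denominators are disjoint and lie inside the ball in the numerator. For fixed $i$, there are at most $j+k-i+1$ values of $m$. Thus $H_f\ge1$ and, summing over all distinct features,
$$\sum_fe^{-H_f}\le e^{-1}+\sum_{z\ge1}ze^{-z}\le2.\tag{7}$$

We claim that for every $y\in Z$,
$$\kappa(y):=\sum_{f\in\mathcal F(y)}\sqrt{\ell_fH_f/\rho}=O(1).\tag{8}$$
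We use subadditivity of the square root. The private feature contributes $O(1)$ because $L\ge\ln n$. The terms $j+k-i+1$ contribute a convergent series. The logarithm in the feature at scale $i$ is at most
$$\ln\bigl(\operatorname{vol}(y,2^{m+3})/\operatorname{vol}(y,2^{i-1})\bigr).$$
For $i<m$, this is at most $\sum_{i'=i}^{m-1}h_{i'}(y)$. By (6), these scales contribute at most
$$\sum_{i'\in\Lambda,\ i'<m}w_{i'}(y)\sum_{i\le i'}2^{(i-i')/2}=O(1).$$
For $i=m>j+7$, the logarithm is at most $h_{m-1}(y)$, and (6) applies again. For $i=m=j+7$, it is at most $\ln n$, which contributes $O(1)$. This proves (8).

**The random function.** Let $\xi_f$ be independent exponential variables of mean $1$. Put
$$\tau_f=\sqrt{\ell_f/(\rho H_f)},\qquad v(y)=\sum_{f\in\mathcal F(y)}\tau_f\xi_f.$$
The private features make maximizers almost surely unique. Let $\Gamma=\max_f\xi_f/H_f$. By (7), $\Pr[\Gamma>z]\le2e^{1-z}$ for $z\ge1$, so $\mathbb E\Gamma\le3$. Since $v(y)\le\Gamma\kappa(y)$, we have $\mathbb E\max v=O(1)$.

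**Movement.** For distinct $y,y'\in Z$,
$$d(y,y')\le4\sum_{f\in\mathcal F(y)\triangle\mathcal F(y')}\ell_f.\tag{9}$$
If they share no feature, this follows from $d(y,y')\le2^{m(y)}+2^{m(y')}$. Otherwise, let $2^i$ be the length of their shortest shared feature. Then $d(y,y')\le2^{i+1}$, and the feature of $y$ of length $2^{i-1}$ is not shared.

Refine the sequence $(q_t)$ so that each step increases one coordinate. This cannot decrease the total movement. Consider a step that increases coordinate $y$, and let $\Phi\ge0$ be the resulting decrease of the maximum. Call a feature *lost* if the old maximizer has it and the new maximizer does not.

The maximizer can change only if it was $y$. So only features of $y$ can be lost, and for $f\in\mathcal F(y)$ we have almost everywhere
$$\partial\Phi/\partial\xi_f=\tau_f\,\mathbf 1[f\text{ is lost}].$$
The function $\Phi$ is Lipschitz. Integration by parts against the exponential density gives
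$$\mathbb E[\partial\Phi/\partial\xi_f]=\mathbb E\Phi-\mathbb E\bigl[\Phi|_{\xi_f=0}\bigr]\le\mathbb E\Phi.$$
The expected length lost in this step is therefore at most
$$\sum_{f\in\mathcal F(y)}(\ell_f/\tau_f)\,\mathbb E\Phi=\rho\,\kappa(y)\,\mathbb E\Phi.$$
Over all steps, the values $\Phi$ sum to $u_0-u_b$. The features of any one site have total length at most $2\rho$, so the total length gained exceeds the total length lost by at most $2\rho$. Now apply (8) and (9). ∎

## 5. Assigning servers to slots

### 5.1 Weights and prices

At level $j$, draw the following variables, independently of each other and of all other levels:

- for each slot $a$, a function $v_a$ from Lemma 6;
- for each server $s$, a *bonus* $\beta_{j,s}$, uniform on $[0,1]$;
- for each pair $(a,s)$, a tie-breaker $\gamma_{a,s}$, uniform on $[0,1]$.

Join slot $a$ to every server $s$ in $Z_a$ by an edge of weight $v_a(s)+\beta_{j,s}+\gamma_{a,s}$.

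For a set $Q$ of slots and a set $V$ of servers, let $\operatorname{Val}(Q,V)$ be the maximum weight of a matching of *all* of $Q$ into $V$. Call $(Q,V)$ *feasible* if such a matching exists. The maximizer is then almost surely unique. For infeasible pairs, put $\operatorname{Val}=-\infty$.

For a feasible pair, the *price* of $s\in V$ is
$$p_{Q,V}(s)=\operatorname{Val}(Q,V)-\operatorname{Val}(Q,V-s)\in[0,\infty].$$
A nonempty subset of $Q$ is *tight* if it has exactly as many neighbors in $V$ as it has slots.

**Lemma 7.** *As long as the pair stays feasible and $s$ stays in $V$, the price of $s$ does not decrease when we add a slot, delete a server, or remove a tight set together with its neighbors.*

*Proof.* For the first two operations, let $Q\subseteq Q'$ and $s\in V'\subseteq V$. We may assume that $(Q',V'-s)$ is feasible. Let $M$ and $M'$ be optimal for $(Q,V)$ and $(Q',V'-s)$. If $M$ avoids $s$, the old price is zero.

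Otherwise follow the alternating path from $s$. Every slot matched by $M$ is matched by $M'$, so the path ends at a server. Switching along the path gives matchings for $(Q,V-s)$ and $(Q',V')$. Hence
$$\operatorname{Val}(Q,V)+\operatorname{Val}(Q',V'-s)\le\operatorname{Val}(Q,V-s)+\operatorname{Val}(Q',V'),$$
which is the claim.

A tight set uses all of its neighbors in every matching of $Q$. Removing it subtracts the same amount from both values that define the price. ∎

### 5.2 The process

Each level maintains a set $Q$ of *active* slots and a set $V$ of *available* servers. Initially $Q=\emptyset$ and $V=S$. At time $t$, process the levels in the order $J,J-1,\dots,1$. Level $j$ does the following.

1. Delete from $V$, one at a time, the servers that are outside $F_{j-1}(t)$ or have been claimed by a higher level. Clean up after each deletion.
2. Consider the newly opened slots one at a time. If a slot has no neighbor in $V$, it *dies*. Otherwise add it to $Q$ and clean up.
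3. Each active slot now *holds* its server in the optimal matching for $(Q,V)$.

To *clean up*, apply the following rules until neither applies.

- **(T)** If there is a tight set, remove it from $Q$ and remove its neighbors from $V$. These slots *die*, and these servers are *pinned*.
- **(P)** If there is no tight set and some $s\in V$ has $\mathbb E\,p_{Q,V}(s)>1$, delete $s$ from $V$. This server is also *pinned*.

A level permanently *claims* every server that it pins or that one of its slots holds. All unspecified choices follow a fixed order.

The expectation in (P) is over a fresh draw of the level-$j$ weights, with $(Q,V)$ fixed. Consequently, **given the randomness of the higher levels, the sequence of states $(Q,V)$ at level $j$ is deterministic.** Only the matching in step 3 uses the actual level-$j$ weights.

Every state is feasible. Indeed, servers are deleted and slots are added only when there is no tight set. Hall's condition then holds with slack, so it survives the operation. Rule (T) also preserves feasibility. Note also that the region of a dead slot never again contains an available server.

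**Lemma 8.** *Conditionally on the randomness of the higher levels, level $j$ satisfies the following.*

1. *It pins $O(N_j)$ servers.*
2. *For $0<\epsilon<1$, the expected number of servers that it ever holds and that have $\beta_{j,s}\le1-\epsilon$ is $O(N_j/\epsilon^2)$.*
3. *For each slot, the expected total distance between the servers it holds at consecutive times is $O(\rho_j)$.*

*Proof.* For parts 1 and 2, extend the process after time $T$ by deleting all remaining servers one at a time, with cleanups.

(1) The quantity $\operatorname{Val}(Q,V)$ starts at zero and is always nonnegative. Adding slot $a$ increases it by at most $\max v_a+2$. Rule (T) does not increase it. Deleting a server $s$ decreases it by the current price of $s$, which we denote $p^*(s)$. Therefore
$$\sum_{s\text{ not removed by (T)}}\mathbb E\,p^*(s)=O(N_j).\tag{10}$$
Each use of (P) contributes more than $1$ to this sum. Rule (T) removes at most $N_j$ servers in total.

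(2) A held server almost surely has positive price, because the optimal matching is unique. By Lemma 7, its price stays positive until it leaves $V$. We may ignore the at most $N_j$ servers removed by (T).

For any other server, $p^*(s)=(\beta_{j,s}-\theta)_+$, where $\theta\in\mathbb R\cup\{\infty\}$ is independent of $\beta_{j,s}$. When $\theta\le1-\epsilon$, the conditional expectation of this price is at least $\epsilon^2/2$. Hence
$$\Pr[p^*(s)>0,\ \beta_{j,s}\le1-\epsilon]\le\Pr[\theta\le1-\epsilon]\le2\epsilon^{-2}\,\mathbb E\,p^*(s).$$
Sum over $s$ and use (10).

(3) Fix a slot $a$. In each state in which it is active, define for each site $y\in Z_a$
$$q(y)=\min\{p_{Q-a,V}(s)-\beta_{j,s}-\gamma_{a,s}:\ s\in V\text{ is located at }y\},$$
with $\min\emptyset=\infty$. These functions do not depend on $v_a$. By Lemma 7, they are nondecreasing over time. Moreover,
$$u:=\operatorname{Val}(Q,V)-\operatorname{Val}(Q-a,V)=\max_y\bigl(v_a(y)-q(y)\bigr),$$
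and the server held by $a$ is located at the maximizer.

At the first time $a$ holds a server, $u\le\max v_a+2$. At the last such time, fix any neighbor $s\in V$ of $a$. Weights are nonnegative, so
$$u\ge-p_{Q-a,V}(s)\ge-p_{Q,V}(s).$$
Cleanup has finished at that time, so $\mathbb Eu\ge-1$. Thus the expected decrease of $u$ is $O(1)$. Apply Lemma 6 conditionally on all variables other than $v_a$, and take expectations. ∎

### 5.3 Dead slots leave few servers behind

If a level-$j$ slot $a$ dies at time $t_a\le T$, call the servers of $F_{j-1}(t_a)$ in its region *stranded*. Let $G_j$ be the set of all servers stranded at level $j$. Such a server was no longer available at time $t_a$, although it belonged to $F_{j-1}(t_a)$. Therefore:

> $(*)$ By the time a server is stranded at level $j$, it has been pinned at level $j$ or claimed by a higher level.

The higher levels may claim many servers over time. However, they mostly claim servers with a high bonus, and these form a sparse random set. The next proof shows that such a set cannot fill many regions.

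**Lemma 9.** $\sum_j\rho_j\,\mathbb E|G_j|=O\bigl(\sum_j\rho_jN_j\bigr)$.

*Proof.* Fix $j$ with $N_j\ge1$; otherwise $G_j$ is empty. Call $s$ *lucky* if $\beta_{j+z,s}>1-1/(100z^2)$ for some $1\le z\le J-j$. Servers are lucky independently, each with probability at most $1/50$. Let $\mathcal L$ be the set of lucky servers. By $(*)$ and parts 1 and 2 of Lemma 8,
$$\mathbb E|G_j\setminus\mathcal L|=O\Bigl(\sum_{z=0}^{J-j}(1+z)^4N_{j+z}\Bigr).\tag{11}$$

Order $S$ so that every set $F_{j-1}(t)$ is an initial segment. This induces an order on the servers in each region. Let $\mathcal Y$ be the family of sets obtained by choosing an initial segment, possibly empty, in the region of each level-$j$ slot and taking the union. This family is deterministic, and $G_j\in\mathcal Y$.

The family has at most $2^{m+N_j}$ members of size $m$. To see this, go through the slots in a fixed order and record how many new servers each segment adds to the union. These $N_j$ numbers sum to $m$. They determine the union, because the new servers are always the first ones in that region not yet included.

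Put
$$\Delta=\max_{Y\in\mathcal Y}\bigl(|Y\cap\mathcal L|-|Y\setminus\mathcal L|\bigr).$$
Since $4/50+1/4\le1/3$, independence gives
$$\mathbb E\,4^\Delta\le\sum_{Y\in\mathcal Y}3^{-|Y|}\le\sum_{m\ge0}2^{m+N_j}3^{-m}=3\cdot2^{N_j}.$$
By Jensen's inequality, $\mathbb E\Delta\le2N_j$. Since $|G_j|\le2|G_j\setminus\mathcal L|+\Delta$, the bound (11) also holds for $\mathbb E|G_j|$.

Finally, multiply by $\rho_j=2^{-z}\rho_{j+z}$ and sum over $j$. The series $\sum_z(1+z)^42^{-z}$ converges. ∎

## 6. Proof of Theorem 1

We now construct the sets $O(t)$ required by Lemma 2. At the end of time $t$, level $j$ has two kinds of *carriers*:

- each active slot is a carrier, and its *position* is the server it holds;
- each server of $B_j(t)$ in the region of a dead level-$j$ slot is a carrier, and it is its own position.

A carrier of the second kind is stranded by time $t$, since $F_{j-1}$ shrinks over time. Thus level $j$ has at most $N_j+|G_j|$ carriers in total. Each stays in one $j$-cluster and exists during one interval of time. For the second kind, the interval property follows from Lemma 3(2).

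**The positions are distinct.** Within a level, active slots hold distinct available servers, while carriers of the second kind are unavailable.

Now let $j<j'$, and let $s$ be a position at level $j'$. Then $s\in F_{j'-1}(t)\subseteq F_j(t)$, so $s\notin B_j(t)$. Also, $s$ has been claimed by a level at least $j'$, either because it is held or by $(*)$. So $s$ is unavailable at level $j$. Hence it is not a position of either kind at level $j$.

All positions lie in $F_0(t)$.

**There are enough carriers.** Assign $B_j(t)$ to distinct slots as in Lemma 5. Map each server to its slot if that slot is active, and to itself otherwise. This is an injection into the carriers, and it preserves $j$-clusters. Therefore every $j$-cluster $C$ has at least
$$|B_j(t)\cap C|=|A_j(t)\cap C|$$
level-$j$ carriers.

**The algorithm.** In each $j$-cluster $C$, select exactly $|A_j(t)\cap C|$ level-$j$ carriers, keeping as many as possible of those selected at time $t-1$. Let $O_j(t)$ be the set of positions selected at level $j$. Put
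$$O(t)=(S\setminus F_0(t))\ \cup\ \bigcup_{j=1}^JO_j(t).$$
This union is disjoint. The sets $A_j(t)$ partition $U_0(t)$, so $|O(t)|=t$. Everything used to construct $O(t)$ is known at time $t$. Serve the requests by Lemma 2.

**The cost.** Edges of $M_0(t)$ have length at most $1$, hence length zero. As signed measures on $X$, we therefore have
$$O(t)-R_t=\sum_{j=1}^J\bigl(O_j(t)-A_j(t)\bigr).$$
By Lemma 2, it suffices to bound the total movement of each summand in the transportation norm.

The change of $O_j-A_j$ in one step has two parts. The first consists of the moves of slots that stay selected. By Lemma 8(3), their expected total length over all steps is $O(\rho_jN_j)$.

The second part has one signed unit mass for each carrier entering or leaving the selection, and one for each request entering or leaving $A_j$. Its total mass in every $j$-cluster is zero. So its norm is at most $\rho_j$ times the number of these events.

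By Lemma 3(2), each request enters $A_j$ at most once and leaves at most once. This gives at most $2|U_{j-1}(T)|\le2N_j$ request events. Suppose that in some cluster $x$ selected carriers disappear in a step and the required number of carriers changes by $\delta$. Then at most $2x+|\delta|$ carriers enter or leave the selection there. Each carrier disappears at most once, and the values $|\delta|$ sum to at most the number of request events. Hence there are $O(N_j+|G_j|)$ events in total.

Lemmas 9 and 5 now give, for the fixed partitions,
$$\mathbb E[\mathrm{cost}]=O\Bigl(\sum_j\rho_j\bigl(N_j+\mathbb E|G_j|\bigr)\Bigr)=O\Bigl(\sum_j\rho_jN_j\Bigr)=O(kLW).$$
Average over the partitions using (1). Since $L=O(\log n)$ and $k=O(\log\log n)$, the theorem follows. ∎

**What remains open.** We do not determine whether the optimal ratio is exactly $\Theta(\log n)$. The factor $\log\log n$ enters only through (5), the count of extra slots.

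## References

[B+26] N. Bansal, S. Gollapudi, P. Jabbarzade, D. Panigrahi, M. Purohit, M. Roghani. A constant-competitive algorithm for stochastic online metric matching. arXiv:2612.12210.

[BBGN14] N. Bansal, N. Buchbinder, A. Gupta, J. Naor. A randomized $O(\log^2k)$-competitive algorithm for metric bipartite matching. *Algorithmica* 68, 2014. Preliminary version in ESA 2007.

[FK26] C. Fan, M. Kang. Constant competitive ratios for stochastic online metric matching. arXiv:2611.40856.

[FMV26] J. Fakcharoenphol, P. Manurangsi, P. Vajanopath. $O(1)$-competitive stochastic online metric matching in general metrics. arXiv:2611.39159.

[FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *J. Comput. Syst. Sci.* 69, 2004.

[GL12] A. Gupta, K. Lewi. The online metric matching problem for doubling metrics. ICALP 2012.

[GRV26] P. Gor, S. Roy, K. Varadarajan. Near-optimal online metric matching on $\Delta$-ary HSTs. arXiv:2609.25292.

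[KMV94] S. Khuller, S. Mitchell, V. Vazirani. On-line algorithms for weighted bipartite matching and stable marriages. *Theor. Comput. Sci.* 127, 1994.

[KP93] B. Kalyanasundaram, K. Pruhs. Online weighted matching. *J. Algorithms* 14, 1993.

[KV05] A. Kalai, S. Vempala. Efficient algorithms for online decision problems. *J. Comput. Syst. Sci.* 71, 2005.

[MNP06] A. Meyerson, A. Nanavati, L. Poplawski. Randomized online algorithms for minimum metric bipartite matching. SODA 2006.

[Sha62] L. Shapley. Complements and substitutes in the optimal assignment problem. *Naval Res. Logist. Quart.* 9, 1962.

[Tal14] M. Talagrand. *Upper and Lower Bounds for Stochastic Processes.* Springer, 2014.

[YY24] M. Yang, S. H. Yu. Online metric matching: Beyond the worst case. arXiv:2407.14785; *Operations Research* 74, 2026.
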